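\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{MainThm}{Theorem}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sC}{\mathsf C}
\newcommand{\sL}{\mathsf L}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\MCG}{\mathsf{MCG}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Xx}{\mathcal X}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Qq}{\mathcal Q}
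\newcommand{\Ff}{\mathcal F}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Rr}{\mathcal R}

\begin{document}

\title[Maximal components in arbitrary rank]{Invariant pseudo-K\"ahler structures on maximal components in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Lie group of Hermitian type of any real rank, we show that the space of maximal surface group representations has a complex structure which is invariant under the full mapping class group and for which the Goldman symplectic form is pseudo-K\"ahler. The singular points are included. The same holds for the Hitchin components of all split real groups.

In rank two such structures come from the uniqueness of equivariant minimal surfaces, which fails in higher rank. We construct instead an equivariant local diffeomorphism from the character variety to the moduli space of minimal surfaces. The proof has two parts: an h-principle for singular symplectic spaces, and the construction of a formal solution using Higgs bundles.
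\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\Gamma$, mapping class group $\MCG$ and Teichm\"uller space $\Tt$. Let $\sG$ be a connected semi-simple linear Lie group. The character variety $\Xx(\Gamma,\sG)$ is the space of conjugacy classes of reductive representations $\Gamma\to\sG$. Fixing the conjugacy class of the centralizer and passing to connected components divides it into manifolds, which we call \emph{strata}. Every stratum carries the Goldman symplectic form $\omega$ \cite{Goldman}, and $\MCG$ preserves $\omega$.

For $\sG=\PSL(2,\R)$, a component of Fuchsian representations is a copy of $\Tt$. It has an invariant complex structure, and $\omega$ is a multiple of the Weil--Petersson K\"ahler form. One would like to know how much of this survives for the space $\Xx^{\max}(\Gamma,\sG)$ of maximal representations into a group of Hermitian type. Alessandrini and Collier \cite[Theorem 1]{AC}, using \cite{CTT}, proved that $\Xx^{\max}(\Gamma,\sG)$ has an invariant complex structure when $\sG$ has real rank two, and they asked if it is compatible with $\omega$. We remove the hypothesis on the rank and obtain compatibility as well.

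\begin{MainThm}\label{thm:main}
Let $\sG$ be a connected semi-simple linear Lie group of Hermitian type, of arbitrary real rank. Then $\Xx^{\max}(\Gamma,\sG)$ has a mapping class group invariant structure of normal complex analytic space with the following property. Every stratum is a complex submanifold, on which the Goldman form is the K\"ahler form of a pseudo-K\"ahler metric with exactly $3g-3$ negative complex directions.
\end{MainThm}

The sign of $\omega$ is chosen so that it is positive on the moduli space of Higgs bundles over a fixed Riemann surface.

\begin{Remark}
The closest earlier results concern rank two. Collier, Toulisse and Wentworth \cite[Theorem H]{CTW} found an invariant pseudo-K\"ahler metric of this signature, compatible with $\omega$, on the stable locus of maximal $\mathsf{SO}(2,n)$-representations and on the rank two Hitchin components. For the latter, the complex structure is due to Labourie \cite{Lab17}, and the metric was also obtained by El Emam and Sagman \cite{ES}; see also \cite{RT}.
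\end{Remark}

\subsection{Minimal surfaces and the Goldman form}
Write $\Xx=\Xx^{\max}(\Gamma,\sG)$. The nonabelian Hodge correspondence identifies $\Tt\times\Xx$ with a universal moduli space of Higgs bundles, which is a complex space. The pairs $(\Sigma,\rho)$ whose harmonic map is conformal form a complex subspace $\Nn$, the moduli space of equivariant minimal surfaces. In rank two the projection $\Nn\to\Xx$ is bijective, and this gives the complex structure of \cite{AC}. In rank at least three it is in general not injective, by the work of Markovi\'c, Sagman and Smillie \cite{Mar,MSS,SS}.

To pull back the complex structure of $\Nn$, however, one only needs an equivariant \emph{local} diffeomorphism $\Xx\to\Nn$, and it need not be a section of the projection. We construct such a map for a class of components which we call \emph{admissible} (Definition \ref{def:adm}). It includes the maximal components and the Hitchin components. The \emph{Fuchsian locus} $\Ff\subset\Xx$ is the set of representations which preserve a totally geodesic hyperbolic plane in the symmetric space. We also write $\omega$ for the pullback of the Goldman form to $\Nn$, where it has type $(1,1)$ but may be degenerate.

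\begin{MainThm}\label{thm:etale}
Let $\Xx$ be admissible. There are an $\MCG$-equivariant local diffeomorphism $\Phi:\Xx\to\Nn$, mapping strata to strata, and an invariant smooth function $u$ on $\Xx$ such that, for the complex structure pulled back by $\Phi$:
\begin{enumerate}
\item on every stratum $\omega=\Phi^*\omega+dd^cu$, and this form has exactly $3g-3$ negative complex directions;
\item on a neighborhood of $\Ff$, $u$ vanishes and $\Phi$ is a section of $\Nn\to\Xx$.
\end{enumerate}
\end{MainThm}

By (2), near the Fuchsian locus the complex structure is the one given by minimal surfaces, as in \cite{AC}.

\begin{MainCor}\label{cor}
Theorem \ref{thm:main} also holds for the union of the Hitchin components of a split real group of any rank. In the maximal case and in the Hitchin case, there is an equivariant holomorphic map $\Xx\to\Tt$ which is a submersion on every stratum and is given on $\Ff$ by uniformization. The quotient $\Xx/\MCG$ is a normal complex space which maps holomorphically to the moduli space of curves.
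\end{MainCor}

\begin{Remark}
Away from $\Ff$ the complex structure depends on choices, and we do not claim that $\Phi$ is injective. We also do not decide whether some other invariant complex structure makes $\omega$ definite. For definite metrics in the case of $\mathsf{SL}(3,\R)$, see \cite{KW}.
\end{Remark}

\subsection{The h-principle}
For a fixed Riemann surface $\Sigma$, the Hopf differential describes $\Xx$ locally as a product of the fiber of $\Nn$ over $\Sigma$ with $H^0(\Sigma,K^2)$. Trading the second factor for a small ball in $\Tt$ gives local maps $\Xx\to\Nn$ depending on $\Sigma$. We first glue these maps away from a discrete set. We then push this set to infinity, using the noncompactness of the moduli space of curves.

The strategy is that of Gromov's h-principle for open manifolds \cite{Gromov}. Our maps are symplectic of codimension zero and our spaces are singular, so we give a direct proof. It borrows the idea of fragmentation from Thurston \cite{Thurston} and the lifting construction of symplectic folding from Lalonde and McDuff \cite{LM}. The last step is close in spirit to symplectic excision \cite{KT}. A recent preprint \cite{GLA} shows that almost complex structures on open manifolds are homotopic to integrable ones. That statement involves no group action, singularities or symplectic form, and we do not use it.

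\subsection{Organization of the paper}
Section \ref{sec:prelim} collects what we need about character varieties and Higgs bundles, and locates the parts of $\Xx/\MCG$ which do not reach infinity. Section \ref{sec:imm} constructs symplectic immersions which avoid prescribed sets. The h-principle is proved in Section \ref{sec:glue}. In Section \ref{sec:final} we build the formal solution and deduce the theorems.

\section{Character varieties and Higgs bundles}\label{sec:prelim}

This section fixes notation and describes $\Xx$ near its singular points.

\subsection{Admissible components}
Let $\sH<\sG$ be a maximal compact subgroup, $\fg=\fh\oplus\fm$ the Cartan decomposition and $\langle\ ,\ \rangle$ the Killing form. A $\sG$-Higgs bundle on $\Sigma\in\Tt$ is a holomorphic $\sH_\C$-bundle $\Pp$ with a section $\varphi\in H^0(\Pp[\fm_\C]\otimes K)$. Equivariant harmonic maps $\widetilde\Sigma\to\sG/\sH$ identify $\Xx(\Gamma,\sG)$ with the moduli space of poly-stable $\sG$-Higgs bundles on $\Sigma$ \cite{Hit87,Simpson,GGM}.

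\begin{Definition}\label{def:adm}
An $\MCG$-invariant union $\Xx$ of connected components of $\Xx(\Gamma,\sG)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] every representation in $\Xx$ is Anosov and has compact centralizer;
\item[(A2)] for every $\Sigma\in\Tt$ and every $x\in\Xx$, the corresponding Higgs bundle has a section $e\in H^0(\Pp[\fm_\C]\otimes K^{-1})$ with $\langle\varphi,e\rangle=1$.
\end{enumerate}
\end{Definition}

We use the Anosov property only through three consequences \cite{Lab08,GW}. The representations are discrete and faithful; $\MCG$ acts properly discontinuously on $\Xx$; and the shortest translation length of a nontrivial element of $\Gamma$ is bounded away from zero on compact subsets of $\Xx$.

\begin{Proposition}\label{prop:adm}
The space of maximal representations into a group of Hermitian type is admissible. So is the union of the Hitchin components of a split group.
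\end{Proposition}

\begin{proof}
For (A1), see \cite{BILW,BIW,GW} in the maximal case and \cite{Hit92,Lab06,GW} in the Hitchin case. Condition (A2) depends only on the adjoint group, and it is enough to find $e$ in one noncompact simple factor. So let $\sG$ be simple.

Suppose $\sG$ is of tube type and has rank $k$, and write $\varphi=\varphi^++\varphi^-$ according to $\fm_\C=\fm^+\oplus\fm^-$. There is a polynomial $\det$ of degree $k$ on $\fm^-$ which $\sH_\C$ preserves up to scalars. For a maximal Higgs bundle, $\det\varphi^-$ vanishes nowhere, after possibly exchanging $\fm^+$ and $\fm^-$ \cite[Sections 2, 4 and 5]{BGR}. The spaces $\fm^\pm$ are isotropic and dual to each other. Hence the value of $\frac1k\,d\log\det$ at $\varphi^-$ is a holomorphic section $e$ of $\Pp[\fm^+]\otimes K^{-1}$, and $\langle\varphi,e\rangle=1$ by Euler's identity. If $\sG$ is not of tube type, the Higgs bundle reduces to the identity component of the normalizer of a maximal subalgebra of tube type \cite[Section 6]{BGR}, and the same formula applies.

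In a Hitchin component, $\varphi$ is the sum of the lowering element of a principal $\mathfrak{sl}_2$-triple and of highest weight vectors \cite{Hit92}. We take for $e$ a multiple of the raising element.
\end{proof}

\begin{Remark}
The last argument works verbatim for the magical triples of \cite{BCGGO}. Thus an invariant union of components consisting of Anosov representations is admissible if these are Cayley components for every $\Sigma$. Compactness of the centralizers is proved in \cite{BCGGO}.
\end{Remark}

From now on $\Xx$ is admissible.

\subsection{Local structure}\label{ss:local}
Let $B$ be a manifold. A function on an open subset of $B\times\Xx$ is \emph{smooth} if its lift to $B\times\Hom(\Gamma,\sG)$ is locally the restriction of a smooth function on $B\times\sG^{2g}$. Subsets carry the restrictions of smooth functions. This defines smooth maps and diffeomorphisms. A map is \emph{\'etale} if it is locally a diffeomorphism onto an open set, carrying strata onto strata.

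A differential form on $B\times\Xx$ is a collection of forms on the manifolds $B\times Z$, for $Z$ a stratum. It is \emph{smooth} if it is locally a finite sum of terms $f_0\,df_1\wedge\dots\wedge df_k$ with the $f_i$ smooth. (The form $\omega$ need not be smooth in this sense.) The sets $\{b\}\times Z$ are called \emph{slices}. A smooth $1$-form is \emph{horizontal} if it vanishes on slices. The Hamiltonian vector field $\xi_f$ is defined on slices by $\iota_{\xi_f}\omega=df$.

The following is the usual local model, as in \cite{Hueb}, with the mapping class group taken into account.

\begin{Proposition}\label{prop:model}
Let $x=[\rho]\in\Xx$ have centralizer $\sC$ and stabilizer $F<\MCG$. There is a compact extension $\widehat\sC$ of $F$ by $\sC$, acting linearly and symplectically on $V=H^1(\Gamma,\fg_\rho)$, with the following property. If $m$ is the quadratic moment map of $\sC$, then a neighborhood of $x$ is $F$-equivariantly diffeomorphic to a neighborhood of the origin in $m^{-1}(0)/\sC$, preserving strata and symplectic forms.
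\end{Proposition}

\begin{proof}
By \cite{Ker}, $F$ is a group of automorphisms of some $\Sigma\in\Tt$. Let $\widehat\sC$ be the group of their lifts to the flat bundle of $\rho$, and let $D$ be the flat connection. The harmonic metric is unique because $\sC$ is compact, so $\widehat\sC$ preserves it. Near $0$, the set
\[\Ss=\{a\in\Omega^1(S,\fg_\rho)\ |\ D^*a=0\text{ and the curvature of }D+a\text{ is harmonic}\}\]
is a $\widehat\sC$-invariant manifold with tangent space $V$. The form $\int\langle a\wedge a'\rangle$ is symplectic on it. The moment map of $\sC$ pairs the curvature with $H^0(\Gamma,\fg_\rho)$, so it vanishes exactly at the flat connections.

Holonomy gives a map $\sG\times_\sC\Ss\to\sG^{2g}$ which is an embedding near the base point. By Coulomb gauge fixing, its image contains a neighborhood of $\rho$ in $\Hom(\Gamma,\sG)$. The group $\sG$ acts properly there, since evaluating the harmonic map at a point gives a continuous equivariant map to $\sG/\sH$. Hence the symplectic quotient of $\Ss$ by $\sC$ is diffeomorphic to a neighborhood of $x$. The equivariant Darboux theorem completes the proof.
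\end{proof}

We call such a neighborhood a \emph{chart}. Charts are taken to be $F$-invariant and disjoint from their other translates, and a construction made in a chart is always repeated in its translates. Smooth functions in a chart extend to $\sC$-invariant functions on $V$. Therefore, as in \cite{SL}, there are invariant smooth partitions of unity. Also, the sum of a vector field on $B$ and a field $\sum a_i\xi_{f_i}$, with $a_i,f_i$ smooth, has a smooth local flow preserving the strata. Its trajectories exist as long as they stay in a compact set. For the same reason, the implicit function theorem holds with parameters in $\Xx$ or in a subset of $B\times\Xx$.

We will apply Moser's argument in the following form.

\begin{Lemma}\label{lem:moser}
Let $\Omega=\omega+d\theta$, where $\theta$ is a smooth $1$-form on an open subset of $\R\times B\times\Xx$. The set where $\Omega$ is nondegenerate on slices is open. On this set, the lift $\xi$ of $\partial_t$ which is $\Omega$-orthogonal to the slices has a smooth flow. If $G(t,b,x)$ is the flow from time $t_0$ to time $t$, then
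\[G^*\Omega=\Omega|_{t=t_0}+d\alpha,\qquad \alpha=\int_{t_0}^tG^*(\iota_\xi\Omega)\,dt',\]
and $\alpha$ is horizontal, with no $dt$ term.
\end{Lemma}

\begin{proof}
Locally, write $d\theta$ in terms of the differentials of smooth functions $f_1,\dots,f_k$. This gives a linear map $R$ with $\iota_vd\theta=\sum_jR(v)_j\,df_j$. Put $J(c)=\sum c_i\xi_{f_i}$ for $c\in\R^k$. If $v$ is tangent to a slice, then $\iota_v\Omega=\iota_{v+JRv}\,\omega$ on that slice. So $\Omega$ is nondegenerate there exactly when $\det(1+JR)=\det(1+RJ)$ is nonzero. The $k\times k$ matrix $RJ$ has smooth entries, which proves openness. The field
$\xi=\partial_t-J(1+RJ)^{-1}R(\partial_t)$
is of the type considered above. The smooth form $\iota_\xi\Omega$ vanishes on slices and on $\xi$, which gives the properties of $\alpha$. Finally, $G^*\Omega-\Omega|_{t=t_0}-d\alpha$ is closed, is annihilated by $\partial_t$ and vanishes at $t=t_0$. Hence it is zero.
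\end{proof}

\subsection{The universal moduli space}
Put $\Mm=\Tt\times\Xx$, with projection $\pi$ to $\Tt$ and fibers $\Xx_\Sigma$. Let $\Qq\to\Tt$ be the bundle of holomorphic quadratic differentials. Let $E:\Mm\to\R$ be the energy of the harmonic map and $q=\langle\varphi,\varphi\rangle:\Mm\to\Qq$ its Hopf differential. We write $q_\Sigma=q(\Sigma,\cdot)$, and $\Nn$ for the preimage of the zero section. By the first variation formula, there is a conjugate linear isomorphism $\sharp:\Qq_\Sigma\to T_\Sigma\Tt$ such that
\begin{equation}\label{eq:grad}
q(\Sigma,x)^\sharp=-\operatorname{grad}_\Sigma E(\cdot,x)
\end{equation}
for the Weil--Petersson metric.

The next proposition gathers mostly known facts. On the stable locus, (3) and (4) are in \cite{CTW}.

\begin{Proposition}\label{prop:univ}
The space $\Mm$ is a normal complex space on which $\MCG$ acts holomorphically, and $\pi$ and $q$ are holomorphic. For every stratum $Z$, the following hold.
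\begin{enumerate}
\item The energy and all local holomorphic functions are smooth, and $\Tt\times Z$ is a complex submanifold.
\item The form $\omega$ is K\"ahler on $\{\Sigma\}\times Z$. Scaling $\varphi$ defines a $\C^*$-action on $\Xx_\Sigma$ which preserves $Z$. The function $E(\Sigma,\cdot)$ is proper on $\Xx$, and its gradient on $Z$ is a positive multiple of the generator of the action of $\R_{>0}$.
\item The map $q_\Sigma:Z\to\Qq_\Sigma$ is a submersion, and $\Nn$ is normal.
\item The form $\omega$ has type $(1,1)$ on the complex manifold $\Nn\cap(\Tt\times Z)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The complex structure comes from Simpson's relative moduli spaces \cite{Simpson}, pulled back to $\Tt$ as in \cite[Section 7]{AC}. Locally over $\Tt$, framed semi-stable $\sG_\C$-Higgs bundles have a fine moduli space. The Cartan involution, combined with $\varphi\mapsto-\varphi$, acts on it. Framed $\sG$-Higgs bundles form a union $\Rr$ of components of the fixed locus, and $\Mm$ is a union of components of $\Rr/\!/\sH_\C$. At a point of $\Mm$, the obstruction space is dual to the $\fm_\C$-part of the infinitesimal centralizer, which is zero by (A1). So $\Rr$ is smooth over $\Tt$ there. By Luna's slice theorem, $\Mm$ is locally the quotient of a manifold by $\sC_\C$. Thus it is normal and its strata are complex manifolds.

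(1) The Jacobi operator of the harmonic map is invertible, again by (A1). By the implicit function theorem in Sobolev spaces, there is a harmonic metric depending smoothly on $(\Sigma,a)\in\Tt\times\Ss$, whether or not $D+a$ is flat. This shows that $E$ is smooth, and gives a smooth map from $\Tt\times\Ss$ to the space of all triples $(\Sigma,\bar\partial_\Pp,\varphi)$. Kuranishi's gauge fixing map is holomorphic on a full neighborhood in that space; see \cite{Fan,Cao} for this construction. Composing the two maps shows that holomorphic functions are smooth. The derivative along $Z$ is the Hodge isomorphism between the $\sC$-invariant parts of the two deformation spaces. Hence the two smooth structures on $\Tt\times Z$ agree.

(2) This is Hitchin's description of the moduli space as a K\"ahler quotient, with $E$ a proper moment map for the circle action \cite{Hit87,Simpson}. The metric is the $L^2$ norm of harmonic $1$-forms.

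(3) Averaging over $\sC$, we may assume that the section $e$ of (A2) is $\sC$-invariant. For $q'\in\Qq_\Sigma$, the deformation $\varphi+tq'e$ is fixed by $\sC_\C$, so it stays in $Z$ for small $t$. The derivative of $q$ along it is $2q'$. The same deformation shows that $q$ is a submersion on $\Rr$ at these points. So $\Nn$ is locally a quotient of a manifold, and is normal.

(4) Write $\varphi=\psi\,dz$. A tangent vector $v$ to $\Tt\times Z$ is represented by a harmonic Beltrami differential $\mu$ and by variations $\dot a\,d\bar z$ of $\bar\partial_\Pp$ and $\dot\psi$ of $\psi$. Set
\[\eta=(\dot a+\mu\psi)\,d\bar z+\dot\psi\,dz.\]
An infinitesimal gauge transformation $\zeta\in\Omega^0(\Pp[\fh_\C])$ adds $\bar\partial\zeta+[\varphi,\zeta]$ to $\eta$. This adds a nonzero multiple of the Laplacian of $\zeta$ to the $\fh_\C$-component of $D\eta$. Since $D\eta$ pairs to zero with parallel sections, there is a unique representative $\eta_v$ for which this component vanishes, and it is complex linear in $v$. It solves the linearized Hitchin equation with the metric held fixed. So the flat connection varies by $\eta_v+\bar\eta_v$, where the bar is the conjugation fixing $\fg$. As $\fh_\C\perp\fm_\C$, the $(2,0)$-part of $\omega$ is a multiple of
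\[\int\langle\eta_v\wedge\eta_w\rangle=\int\big(\mu_w\langle\dot\psi_v,\psi\rangle-\mu_v\langle\dot\psi_w,\psi\rangle\big)\,dz\wedge d\bar z.\]
For vectors tangent to $\Nn$, the function $\langle\dot\psi,\psi\rangle$ vanishes identically.
\end{proof}

The manifolds $\Nn\cap(\Tt\times Z)$ are the strata of $\Nn$.

\subsection{The Fuchsian locus and the bounded pieces}

\begin{Lemma}\label{lem:fuchs}
The set $\Ff$ is a closed analytic subset of $\Xx_\Sigma$ for every $\Sigma$. There is an equivariant smooth map $p:\Xx\to\Tt$ with $q(p(x),x)=0$ for $x$ near $\Ff$. For $x\in\Ff$, the point $p(x)$ is the quotient of the invariant plane, and the Hessian of $E(\cdot,x)$ at $p(x)$ is a positive multiple of the Weil--Petersson metric.
\end{Lemma}

\begin{proof}
There are finitely many $\sG$-orbits of totally geodesic hyperbolic planes. The stabilizer $\sL$ of an oriented one is reductive and maps to $\PSL(2,\R)$ with compact kernel. A representation in $\Ff$ acts on its plane as a Fuchsian group. So $\Ff$ is the union of the images in $\Xx$ of those components of the spaces $\Xx(\Gamma,\sL)$ which lie over Fuchsian components. On Higgs bundles these maps are holomorphic, and they are proper because they preserve the energy. The first claim follows from Remmert's theorem.

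For $x\in\Ff$, the harmonic maps take values in the invariant plane. So $E(\cdot,x)$ is a multiple of the energy of harmonic maps to a fixed hyperbolic surface. This function has one critical point, with the stated Hessian \cite[Chapter 3]{Tromba}. The implicit function theorem now defines $p$ near $\Ff$. We extend $p$ over one chart after another. In each chart we use a cutoff function to interpolate, along Weil--Petersson geodesics, between the map already defined and a point fixed by the stabilizer. Such points exist by \cite{Ker}, and the geodesics exist and are unique by \cite{Wolpert}.
\end{proof}

A \emph{piece} is a connected component of a set $\{x\in Z\ |\ \MCG_x=F\}$, where $Z$ is a stratum and $F$ a finite group. It is \emph{bounded} if its image in $\Xx/\MCG$ is relatively compact. The h-principle will not apply on bounded pieces, so we must find them.

Let $\Xx_0$ be the set of $x$ such that $p(x)$ is the only fixed point of $\MCG_x$ in $\Tt$ and the Higgs field of $x$ on $p(x)$ is nilpotent. It is closed and invariant. The set $p(\Xx_0)$ is closed and discrete. The fibers of $p|_{\Xx_0}$ are compact, because the nilpotent cone is compact. Put
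\[A=\Ff\cup\Xx_0.\]

\begin{Lemma}\label{lem:pieces}
Every bounded piece lies in $A$. Every piece $Y$ has a complex structure for which $A\cap Y$ is an analytic subset.
\end{Lemma}

\begin{proof}
Let $Y$ have stabilizer $F$, and let $\Sigma\in\Tt^F$. The fixed sets of larger groups are symplectic submanifolds, so $Y$ is open and dense in a component of $Z^F$. Hence $Y$ is a complex submanifold of $\Xx_\Sigma$, and its closure $\overline Y$ is $\C^*$-invariant. The set $\Xx_0\cap Y$ is empty or is the nilpotent locus of $Y$. With Lemma \ref{lem:fuchs}, this proves the second claim.

Suppose $Y$ is bounded and $\Tt^F=\{\Sigma\}$. Then $\overline Y\subset p^{-1}(\Sigma)$, and $p^{-1}(\Sigma)$ maps properly to $\Xx/\MCG$. So $\overline Y$ is compact. A bounded $\C^*$-orbit is nilpotent, and thus $Y\subset\Xx_0$.

Otherwise $\Tt^F$ is the Teichm\"uller space of an orbifold and has positive dimension. We show that $Y$ is then unbounded. For $\Sigma\in\Tt^F$, let $x_\Sigma$ minimize $E(\Sigma,\cdot)$ on $\overline Y$, with minimum $e(\Sigma)$. By Proposition \ref{prop:univ}(2), $x_\Sigma$ is fixed by scaling, so $q(\Sigma,x_\Sigma)=0$. By \eqref{eq:grad},
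\[e(\Sigma')\leq E(\Sigma',x_\Sigma)=e(\Sigma)+o(d(\Sigma,\Sigma'))\qquad\text{as }\Sigma'\to\Sigma.\]
The function $e$ is continuous, since a $k$-quasiconformal map changes energies by a factor of at most $k$. It is therefore nonincreasing along every smooth path in $\Tt^F$, hence constant. Now pinch a curve of the quotient orbifold. We get surfaces $\Sigma_n\in\Tt^F$ containing essential annuli of moduli $M_n\to\infty$. If $\ell_n$ is the translation length of the core curve under $x_{\Sigma_n}$, the energy on the annulus is at least a fixed multiple of $M_n\ell_n^2$. So $\ell_n\to0$, and $x_{\Sigma_n}$ leaves every compact subset of $\Xx/\MCG$.
\end{proof}

\section{Symplectic immersions}\label{sec:imm}

The goal of this section is to construct symplectic \'etale maps whose images avoid small ellipsoids or discrete sets.

\subsection{Dimension two}
Let $(a,y)$ be coordinates on $\R^2$.

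\begin{Lemma}\label{lem:plane}
For $0<\eta<\frac14$ there is a smooth family of area preserving immersions $f_\tau:\{y\geq0\}\to\{y>-\eta\}$, $\tau\in[0,1]$, such that:
\begin{enumerate}
\item $f_0$ is the identity, and all the $f_\tau$ are the identity outside a compact subset of $(-2,2)\times[0,3)$;
\item $f_\tau$ maps $\{y\leq3\}$ into $\{y\leq 3\}$ and changes $a$ by less than $\eta$;
\item $f_1$ maps $\{|a|\leq1\}$ into $\{y>1\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We raise the boundary, let the displaced area escape down thin vertical strips, and coil up the strips. Cut $[-2,2]$ into intervals of length less than $\eta/2$, with midpoints $a_j$. Let $k:\R\to[0,\frac32]$ be smooth, supported in $[-\frac74,\frac74]$, equal to $\frac32$ on $[-\frac32,\frac32]$ and constant near each $a_j$.

Let $c(s)$, $s\geq0$, be a unit speed curve in the disc of radius $\eta/4$ which starts straight down from the origin and is eventually periodic. Let $n$ be its normal and $\kappa$ its curvature. The map $(s,l)\mapsto c(s)+l\,n(s)$ has Jacobian $1-\kappa l$. Substitute $y=-s$ and $a=l-\kappa l^2/2$. For small $\epsilon$, this gives an area preserving immersion of $(-\epsilon,\epsilon)\times(-\infty,0]$ into the disc of radius $\eta/2$ which is the identity for $y>-\epsilon$. Define $w_\tau$ to be the identity on $\{y>\tau k(a)-\epsilon\}$. On the strip $\{|a-a_j|<\epsilon,\ y\leq\tau k(a_j)\}$, define it to be this immersion, with the origin moved to $(a_j,\tau k(a_j))$.

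Choose a function $b(a)$ which vanishes at the endpoints of all the intervals, such that $k-b'$ is nonnegative and has support in the sets $|a-a_j|<\epsilon$. Let $\chi(y)$ equal $1$ for $y\leq2$ and $0$ for $y\geq\frac52$. Let $e_\tau$ be the Hamiltonian flow of $b(a)\chi(y)$, with the sign for which its velocity is $b'(a)\partial_y$ on $\{y\leq2\}$. It preserves the vertical lines through the endpoints. It maps $\{y\geq0\}$ onto $\{y\geq\tau b'(a)\}$, which lies in the domain of $w_\tau$. Then $f_\tau=w_\tau\circ e_\tau$ has the required properties.
\end{proof}

Since each $f_\tau$ preserves area, the map $(\tau,w)\mapsto f_\tau(w)$ pulls $da\wedge dy$ back to $da\wedge dy+d\tau\wedge dH$, for a smooth function $H(\tau,w)$ with compact support in $[0,1]\times(-2,2)\times[0,3)$. Conjugating $f_\tau$ by $(a,y)\mapsto(la,\delta y)$ multiplies $H$ by $l\delta$.

\subsection{Shrinking an ellipsoid to a point}
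Let $y$ be a smooth function near $x\in\Xx$, invariant under $\MCG_x$, with $y(x)=0$ and $\xi_y(x)\neq0$. Extend it to a $\widehat\sC$-invariant function on $V$. By the equivariant Darboux theorem with one prescribed coordinate, we can assume that $V=V'\oplus\R^2$, that $\widehat\sC$ acts trivially on $\R^2$, and that $y$ is the last coordinate. The chart then becomes a neighborhood of the origin in a symplectic product $\Xx'\times\R^2$, where $\Xx'$ is the symplectic quotient of $V'$. We say that this chart, with coordinates $(z,a,y)$, is \emph{adapted} to $y$.

Let $\tau:\Xx'\to[0,1]$ be smooth, invariant and compactly supported, with Hamiltonian flow $\phi^s$. For $w=(a,y)$, put
\begin{equation}\label{eq:lift}
h(z,w)=\big(\phi^{H(\tau(z),w)}(z),\ f_{\tau(z)}(w)\big).
\end{equation}
The map $(s,z)\mapsto\phi^s(z)$ pulls the symplectic form $\omega'$ of $\Xx'$ back to $\omega'+ds\wedge d\tau$. Hence $h^*\omega=\omega+dH\wedge d\tau+d\tau\wedge dH=\omega$. Since $h$ preserves $\tau$, it can be inverted locally by solving first for $w$ and then for $z$. So $h$ is an equivariant symplectic \'etale map. It is the identity outside the support of $\tau$.

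\begin{Proposition}\label{prop:shrink}
Let $\nu$ be a positive definite $\widehat\sC$-invariant quadratic form on $V$, such that $\{\nu\leq2\}$ lies in a chart with stabilizer $F$. There is an $F$-equivariant symplectic \'etale map
\[h:\{0<\nu<2\}\longrightarrow\{1<\nu<2\}\]
between these subsets of $\Xx$ which is the identity on $\{\nu\geq\frac32\}$.
\end{Proposition}

\begin{proof}
We work inside $\{\nu<2\}$, and all maps are equivariant, symplectic and \'etale. We claim that for $0<c<c'<2$ there are $\delta'>0$ and a map $\{\nu>c-\delta'\}\to\{\nu>c+\delta'\}$ which is the identity on $\{\nu\geq c'\}$.

Put $y=\nu-c$. Rays from the origin lie in strata, so $\xi_y\neq0$ on the compact set $\{y=0\}$. Cover this set by the $F$-orbits of finitely many open sets
\[U_j=\operatorname{int}\{\tau_j=1\}\times(-l_j,l_j)^2,\qquad j=1,\dots,n.\]
Here $\tau_j$ is a cutoff function in a chart adapted to $y$. This chart contains $\operatorname{supp}\tau_j\times[-2l_j,2l_j]^2$ and lies in $\{0<\nu<c'\}$. Let $\eta,\delta>0$ with $n\eta<4^{-n-1}$, and put $\delta_j=4^{-j}\delta$. Rescale the family of Lemma \ref{lem:plane} by $l_j$ in $a$ and by $\delta_j$ in $y$, and translate it down by $j\eta\delta$. Let $h_j$ be the resulting map \eqref{eq:lift}, extended by the identity. Then:
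\begin{itemize}
\item $h_j$ maps $\{y\geq-j\eta\delta\}$ into $\{y\geq-(j+1)\eta\delta\}$;
\item $h_j$ is the identity on $\{y\geq3\delta_j\}$;
\item $h_j$ maps the points of $U_j$ in its domain into $\{y>3\delta_{j+1}\}$.
\end{itemize}
So $h_n\circ\dots\circ h_1$ is defined on $\{y\geq-\eta\delta\}$. The map $h_j$ changes $a$ by at most $\eta l_j$. For fixed $\eta$, its displacement in $z$ and $y$ tends to zero with $\delta$. Choose first $\eta$ and then $\delta$ small. By the Lebesgue number lemma, each point with $-\eta\delta\leq y\leq3\delta_1$ lies, together with all its successive images, in a translate of a single $U_j$. The map $h_j$ sends it into $\{y>3\delta_{j+1}\}$, where the later maps do not move it. The image of the composition therefore lies in $\{y>3\delta_{n+1}\}$. This proves the claim.

By compactness of $[2^{-k},2^{1-k}]$, a finite composition of such maps gives a map $h^{(k)}:\{\nu>2^{-k}\}\to\{\nu>2^{1-k}\}$ which is the identity on $\{\nu\geq3\cdot2^{-k}\}$. The sequence $h^{(1)}\circ\dots\circ h^{(k)}$ is eventually constant near each point of $\{\nu>0\}$. Its limit is $h$.
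\end{proof}

\subsection{Removing a discrete set}
Recall that $A=\Ff\cup\Xx_0$.

\begin{Proposition}\label{prop:punct}
Let $P\subset\Xx$ be a closed, discrete, invariant set disjoint from $A$. There is an equivariant symplectic \'etale map $\Xx\to\Xx\setminus P$ which is the identity near $A$.
\end{Proposition}

\begin{proof}
We work in $\Xx/\MCG$. We claim that for every compact set $L$ there is a compact set $L'$ such that, for each piece $Y\not\subset A$, all the bounded components of $Y\setminus L$ lie in $L'$. Let $L^+$ be a compact neighborhood of $L$, and cover $\partial L^+$ by finitely many balls in charts, disjoint from $L$. The orbit types of $\widehat\sC$ on $m^{-1}(0)$ are finitely many semi-algebraic sets. So each ball is a finite union of connected subsets of pieces. Hence only finitely many components of the sets $Y\setminus L$ meet $\partial L^+$. Let $L'$ be the union of $L^+$ and the closures of the bounded ones among them. A component which misses $L^+$ is a whole piece, and if it is bounded then it lies in $A$ by Lemma \ref{lem:pieces}. This proves the claim.

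Choose an exhaustion by compact sets with $L_0=L_1=\emptyset$ and $L_j\cup L_j'\subset\operatorname{int}L_{j+1}$, taking $L_0'=\emptyset$. Put $P_1=P$, and suppose $P_j$ is closed, discrete and disjoint from $A\cup L_j$. Each of the finitely many points of $P_j\cap L_{j+1}$ can be joined to the complement of $L_{j+1}$ by a path in its piece which avoids $L_{j-1}$. By Lemma \ref{lem:pieces}, $A$ has real codimension at least two in this piece. So the path can also avoid $A$ and any given discrete set of other points. Hamiltonian vector fields of invariant functions span the tangent spaces of the pieces. Moving the points one at a time, we get an equivariant Hamiltonian diffeomorphism $g_j$, with compact support in $\Xx/\MCG$ disjoint from $A\cup L_{j-1}$, such that $P_{j+1}=g_j(P_j)$ misses $L_{j+1}$.

The supports are locally finite. So the sequence $g_1^{-1}\circ\dots\circ g_j^{-1}$ is locally eventually constant, and its limit $h$ is symplectic, \'etale and the identity near $A$. If $h(x)\in P$, then $x\in P_j$ for all large $j$, which is impossible.
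\end{proof}

\section{Gluing local solutions}\label{sec:glue}

We now prove the h-principle. Its input is a family of local solutions, which we define first.

\subsection{Families of solutions}
Let $W\subset B\times\Xx$ be open, and let $\Phi:W\to\Nn$ be such that $(b,\Phi):W\to B\times\Nn$ is \'etale. A function $u$ on $W$ is \emph{regular} if it is locally a smooth function of $b$ and of finitely many functions $f\circ\Phi$ with $f$ holomorphic. We define $d^cu$ by identifying $W$ locally with $B\times\Nn$ and applying $d^c$ in the second variable, with the convention $dd^c|z|^2>0$. By Proposition \ref{prop:univ}(1), $u$ and $d^cu$ are smooth. Holomorphic functions embed $\Nn$ locally in some $\C^k$, so there are regular partitions of unity.

\begin{Definition}
A \emph{family} on $W$ consists of such a map $\Phi$, a regular function $u$ and a horizontal $1$-form $\alpha$, with
\begin{equation}\label{eq:family}
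\Phi^*\omega+dd^cu=\omega+d\alpha .
\end{equation}
On each slice, $\omega$ then has type $(1,1)$ for the complex structure pulled back by $\Phi$, and we require it to have $3g-3$ negative directions. A family is \emph{stationary} on an open set if there $\alpha=0$ and $\Phi$, $u$ are locally independent of $b$. A \emph{solution} is a family for which $B$ is a point.
\end{Definition}

We denote a family simply by $\Phi$. Families can be pulled back by smooth maps $B'\to B$, and by symplectic \'etale maps between open subsets of $\Xx$. For $\Kk\subset B\times\Xx$ and $U\subset\Xx$, we write $\Kk|_U=\Kk\cap(B\times U)$.

\begin{Lemma}\label{lem:frag}
Let $\Kk\subset B\times\Xx$ be compact, and let $D_1,\dots,D_n\subset\Xx$ be open sets covering its projection. Let $\Phi$ be a family near $[0,1]\times\Kk$, with restrictions $\Phi_t$. There are families
\[\Phi_0=\Phi^0,\ \Phi^1,\ \dots,\ \Phi^N=\Phi_1\]
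near $\Kk$ such that $\Phi^{l-1}$ and $\Phi^l$ agree except over a compact subset of some $D_{j(l)}$. If $O\subset B\times\Xx$ is open and $\Phi$ is pulled back from $O$ on $[0,1]\times O$, then all the $\Phi^l$ agree on $O$. If a finite group preserves the data, then the $\Phi^l$ can be chosen equivariant.
\end{Lemma}

\begin{proof}
By connectedness of $[0,1]$, it is enough to join $\Phi_{t_0}$ to $\Phi_t$ for $t$ close to a given $t_0$. Near $\Kk$ we can write $\Phi_t=\Phi_{t_0}\circ G_t$, where $G_t$ is a smooth path of diffeomorphisms over $B$ with $G_{t_0}=\mathrm{id}$. The function $v_t=u_t\circ G_t^{-1}$ is regular with respect to $\Phi_{t_0}$. Write $\alpha=(H\circ G)\,dt+\alpha'$, where $\alpha'$ has no $dt$ term. For a function $\chi$ near $\Kk$ which is regular with respect to $\Phi_{t_0}$, put
\[\Omega^\chi=\Phi_{t_0}^*\omega+dd^c\big(v_{t_0}+\chi\,(v_t-v_{t_0})\big)-d(\chi H\,dt).\]
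By \eqref{eq:family} at $t_0$, this is $\omega$ plus the differential of a smooth form, and it equals $\omega$ on the slices with $t=t_0$. So Lemma \ref{lem:moser} gives a flow $G^\chi_t$ near $\Kk$ for $t$ close to $t_0$. By the same lemma, for each such $t$ the triple
\[\Phi_{t_0}\circ G_t^\chi,\qquad \big(v_{t_0}+\chi\,(v_t-v_{t_0})\big)\circ G_t^\chi,\qquad \alpha'_{t_0}+\int_{t_0}^t(G^\chi)^*(\iota_\xi\Omega^\chi)\,dt'\]
satisfies \eqref{eq:family}. Its signature is correct by continuity in $t$.

For $\chi=0$ this family is $\Phi_{t_0}$. For $\chi=1$, equation \eqref{eq:family} reads $G^*\Omega^1=\omega+d\alpha'$. The contraction of this form with $\partial_t$ is the horizontal form $\partial_t\alpha'$. Hence $G^1=G$, and the family is $\Phi_t$.

Now take a regular partition of unity $\chi_1,\dots,\chi_n$ near $\Kk$, subordinate to the sets $B\times D_j$, and use $\chi=\chi_1+\dots+\chi_j$ for $j=0,\dots,n$. Consecutive forms differ only on the support of $\chi_j$. For $t$ close to $t_0$ the trajectories are short, so consecutive families differ only over a compact subset of $D_j$. On $O$ we have $v_t=v_{t_0}$ and $H=0$, so nothing changes there. The construction is equivariant if the $\chi_j$ are invariant.
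\end{proof}

\subsection{Solutions away from a discrete set}

\begin{Theorem}\label{thm:h}
Let $\MCG$ act properly on a manifold $B$, and let $s:\Xx\to B$ be continuous and equivariant. Suppose there is an equivariant family on a neighborhood of the graph of $s$ which is stationary near the graph of $s|_A$. Then there is an equivariant solution on $\Xx$ which agrees near $A$ with the restriction of the family to the graph of $s$.
\end{Theorem}

\begin{proof}
By Proposition \ref{prop:punct}, it is enough to find such a solution on $\Xx\setminus P$, where $P$ is closed, discrete, invariant and disjoint from $A$.

Fix an invariant Riemannian metric on $B$. Choose charts $U_1,U_2,\dots$ with centers $x_k$, and closed balls $C_k\subset U_k$. We require that the translates of the interiors of the $C_k$ cover $\Xx$, and that the translates of the compact sets $\overline{U_k}$ are locally finite. Let $\Ww_x\subset B$ be the closed convex hull of the points $s(\gamma x_k)$ with $x\in\gamma\overline{U_k}$. If the charts are small enough, then $\Ww_x$ lies in a convex ball about $s(x)$ whose product with $\{x\}$ is in the domain of the family. For $x$ near $A$, we can also ask that this product is in the stationary region. The set $\Ww=\bigcup_x\Ww_x\times\{x\}$ is proper over $\Xx$, and $\Ww_{x'}\subset\Ww_x$ for $x'$ near $x$.

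Let $A_k$ be the union of $A$ and the translates of $C_1,\dots,C_k$. We construct by induction closed discrete invariant sets $P_k$ disjoint from $A$, and equivariant families $\Psi_k$, such that:
\begin{itemize}
\item $\Psi_k$ is defined on a neighborhood of $\Ww$ with $B\times P_k$ removed;
\item $\Psi_k$ is stationary near $\Ww|_{A_k}$;
\item $\Psi_k$ and $P_k$ agree with $\Psi_{k-1}$ and $P_{k-1}$ near $A$, and outside the translates of $U_k$.
\end{itemize}
We start with the given family and $P_0=\emptyset$.

\emph{Fragmentation on a sphere.} Let $w$ be the squared norm in the chart $U_k$. Choose a sphere $Y=\{w=c\}$ which encloses $C_k$ and misses $P_{k-1}$. Let $b(t)$ be the geodesic from $b(0)=s(x_k)$ to $b(1)=b$. Pulling back $\Psi_{k-1}$ by $(t,b)\mapsto b(t)$ gives a family $\Phi$ near $[0,1]\times\Ww|_Y$. Here $\Phi_1=\Psi_{k-1}$, while $\Phi_0=\Psi_{k-1}(s(x_k),\cdot)$ is stationary and is defined over all of $U_k\setminus P_{k-1}$. The family $\Phi$ is stationary on $[0,1]\times O$, for some neighborhood $O$ of $\Ww|_{Y\cap A_{k-1}}$. Choose a compact neighborhood $\Kk$ of $\Ww|_Y$, invariant under the stabilizer of $x_k$, such that $\Phi$ is defined near $[0,1]\times\Kk$ and $\Kk|_{A_{k-1}}\subset O$.

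Cover $Y$ by the orbits of finitely many sets
$D_j=\{|z|^2+a^2<r_j^2,\ |y|<r_j\}$
in charts adapted to $y=w-c$. Let $D_j'$ be the closure of the set with $r_j$ doubled. We take these so small that $D_j'$ lies in $U_k\setminus(C_k\cup P_{k-1})$ and
\begin{enumerate}
\item[(a)] $\Ww_x\times D_j'\subset\operatorname{int}\Kk$ for all $x\in D_j'$;
\item[(b)] if $D_j'$ meets $A_{k-1}$, then $\Kk|_{D_j'}\subset O$.
\end{enumerate}
Apply Lemma \ref{lem:frag} to $\Kk|_Y$ and the orbits of the $D_j$. The resulting families $\Phi^0,\dots,\Phi^N$ are defined on the part of $\Kk$ over a thin shell $\{|w-c|<\epsilon\}$, where $\epsilon<r_j$ for all $j$.

\emph{Gluing along parallel spheres.} Choose $c<c_1<\dots<c_N<c+\epsilon$. Use $\Phi^0$ over $\{w<c_1\}$, use $\Phi^l$ over $\{c_l<w<c_{l+1}\}$, and use $\Phi^N=\Psi_{k-1}$ outside $\{w\leq c_N\}$. These families fit together across $\{w=c_l\}$, except over the translates of the set $\overline{D_{j(l)}}\cap\{w=c_l\}$. By (b), there is no exception when $D'_{j(l)}$ meets $A_{k-1}$. The glued family is stationary near $\Ww|_{A_k}$, and it agrees with $\Psi_{k-1}$ near $\Ww|_{A_{k-1}}$.

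\emph{Shrinking the exceptional sets.} Each remaining exceptional set lies in $\{\nu_l\leq1\}$, where
\[\nu_l=\frac{|z|^2+a^2}{r_{j(l)}^2}+\frac{(w-c_l)^2}{\delta^2}.\]
For small $\delta$, the ellipsoids $\{\nu_l\leq2\}$ are pairwise disjoint and lie in the shell and in $D'_{j(l)}$. Pull back the glued family by the maps of Proposition \ref{prop:shrink} for these ellipsoids, extended by the identity. By (a), the result $\Psi_k$ is defined near $\Ww$, except over $P_{k-1}$ and the centers of the ellipsoids. Add the orbits of these centers to $P_{k-1}$ to obtain $P_k$. The ellipsoids miss $A_k$, so this completes the induction.

Every point of $\Xx$ has a neighborhood which is affected by only finitely many steps. In the limit we get a closed discrete set $P$ and a family which is stationary near $\Ww|_{\Xx\setminus P}$. Since each $\Ww_x$ is connected, it is the pullback of an equivariant solution on $\Xx\setminus P$.
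\end{proof}

\section{Mapping class group invariant pseudo-K\"ahler structure}\label{sec:final}

It remains to produce the family required by Theorem \ref{thm:h}.

\subsection{A retraction onto the space of minimal surfaces}

\begin{Lemma}\label{lem:retract}
There is an equivariant smooth retraction $r:\Mm\to\Nn$ over $\Tt$, preserving strata, such that $(q,r):\Mm\to\Qq\times_\Tt\Nn$ is a diffeomorphism onto an open set. Moreover
\[r^*\omega=\omega+d\lambda,\qquad\lambda=\Lambda(dq),\]
where $\Lambda$ is an equivariant smooth section of $q^*T^*\Qq$ which vanishes on $\Nn$. At a point $(\Sigma,x)\in\Nn$, the kernel of $dr$ is the orthogonal complement of $\ker dq_\Sigma$ in $T_xZ$.
\end{Lemma}

\begin{proof}
By Proposition \ref{prop:univ}, $q_\Sigma$ is a holomorphic submersion on each of the K\"ahler manifolds $Z$. So for real linear coordinates $y_i$ on $\Qq_\Sigma$, viewed as functions on $\Xx$, the matrix of Poisson brackets $\{y_i,y_j\}$ is invertible. Every $v\in\Qq_\Sigma$ then has a lift orthogonal to $\ker dq_\Sigma$. This lift has the form $\sum c_i\xi_{y_i}$, with $c_i$ smooth in $(\Sigma,v,x)$ and linear in $v$.

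Let $R_t(\Sigma,x)$ be the image of $(\Sigma,x)$ under the time $t$ flow of the lift of $v=-q(\Sigma,x)$. Then $q\circ R_t=(1-t)q$. The map $q$ has weight two under scaling. So for $t<1$ the velocity is a negative multiple of the orthogonal projection of the gradient of $E$ to $(\ker dq_\Sigma)^\perp$. Thus $E$ does not increase, and since it is proper, the flow exists up to $t=1$. Put $r=R_1$. Flowing backwards gives a smooth inverse of $(q,r)$, whose domain is open. It also gives the description of $\ker dr$.

Finally, $r^*\omega-\omega=d\lambda$ with $\lambda=\int_0^1R_t^*(\iota_{\dot R_t}\omega)\,dt$. On $\Mm$, the form $\iota_{\xi_{y_i}}\omega$ is $dy_i$ minus a combination of differentials of coordinates on $\Tt$. It is therefore a combination of differentials of coordinates on $\Qq$, with smooth coefficients. As $q\circ R_t=(1-t)q$, the same is true of $\lambda$. The coefficients vanish where $q=0$, because the $c_i$ do.
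\end{proof}

\subsection{The formal solution}

\begin{Proposition}\label{prop:formal}
Let $B=\Qq\times(0,1)$. There are an equivariant map $s:\Xx\to B$ and a family satisfying the hypotheses of Theorem \ref{thm:h}, such that $\Phi(b,x)=(p(x),x)$ and $u=0$ near the graph of $s|_\Ff$.
\end{Proposition}

\begin{proof}
\emph{Step 1: notation and cutoff functions.} Let $x\in Z$ and $\Sigma=p(x)$, and let $I$ be the complex structure of $\{\Sigma\}\times Z$. Define
\[\ell:T_xZ\to T_\Sigma\Tt,\qquad\ell(\zeta)=(dq_\Sigma\,\zeta)^\sharp.\]
This map is conjugate linear and surjective. Let $T'$ be its kernel and $T''$ the orthogonal complement of $T'$. We can write $\omega|_{T''}=\ell^*\kappa$, where $\kappa$ is a $2$-form on $T_\Sigma\Tt$ which is negative on complex lines. It is computed from the matrix $\{y_i,y_j\}$, so it is continuous in $x\in\Xx$. For $x$ near $\Ff$, let $\Theta$ be the Hessian of $E(\cdot,x)$ at $p(x)$, viewed as an endomorphism. By \eqref{eq:grad}, $dp=\Theta^{-1}\ell$.

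On $\Ff$, the endomorphism $\Theta$ is a positive scalar. So there is an invariant open set $O\supset\Ff$ on which $q(p(x),x)=0$, $\Theta$ is positive, and
\begin{equation}\label{eq:O}
(\Theta L)^*\kappa\quad\text{and}\quad-L^*\omega_{WP}\quad\text{are negative on complex lines}
\end{equation}
for all $L=t\Theta^{-1}+t'\,\mathrm{Id}$ with $t,t'\geq0$ and $t+t'>0$. (It suffices to arrange this for $t+t'=1$.) Let $\beta:\Xx\to[0,1]$ be smooth, invariant, supported in $O$ and equal to $1$ on an invariant open set $O'\supset\Ff$. Let $\chi:\Qq\times\Nn\to[0,1]$ be an invariant regular function with the following two properties. It equals $1$ near the closed set $\{(q,r)(p(x),x)\ |\ x\in\Ff\}$, and its support meets $\Qq\times_\Tt\Nn$ inside the open set $(q,r)(\Tt\times O')$.

\emph{Step 2: the \'etale maps.} Write $b=(\Sigma,q_0,\epsilon)$ with $q_0\in\Qq_\Sigma$. Near the set
\[\Delta=\{(b,x)\ |\ \Sigma=p(x),\ q_0=q(\Sigma,x)\}\]
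we define, using the Weil--Petersson metric,
\begin{align*}
\sigma(b,x)&=\exp_\Sigma\Big(\beta(x)\exp_\Sigma^{-1}p(x)+(1-\beta(x))\,\epsilon\,\big(q(\Sigma,x)-q_0\big)^\sharp\Big),\\
\psi(b,x)&=r(\sigma(b,x),x),\\
v(b,x)&=-\epsilon^{-3}\big(1-\chi(q_0,\psi(b,x))\big)\,d\big(\Sigma,\sigma(b,x)\big)^2.
\end{align*}
On $\Delta$ we have $\sigma=\Sigma$. The derivative of $\sigma$ along the slice is $L\ell$, where $L=\beta\Theta^{-1}+(1-\beta)\epsilon\,\mathrm{Id}$ is invertible.

The graph of $\sigma$ is the subset of $B\times\Mm$ with equation $\pi=\sigma$. Use $(q,r)$ as coordinates on $\Mm$. With $b$ and $r$ fixed, $\pi$ is constant and the derivative of $\sigma$ with respect to $q$ is $L\circ\sharp$. By the implicit function theorem, the equation determines $q$ as a smooth function of $(b,r)$. So $(b,\psi)$ is \'etale near $\Delta$. The function $v$ is regular, since $\sigma=\pi\circ\psi$.

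Fix an invariant metric on the total space $\Qq$. With $y=q(\sigma(b,x),x)$, put $f=-\Lambda(\exp_y^{-1}q_0)$, where $\Lambda$ is evaluated at $(\sigma(b,x),x)$. By Lemma \ref{lem:retract},
\[\Omega_1:=\psi^*\omega+dd^cv=\omega+d\theta,\qquad\theta=(\sigma,x)^*\lambda-df+d^cv.\]
At points of $\Delta$, the form $\theta$ vanishes on the slice. Indeed, $df=\Lambda(dy)$ there, and $v$ vanishes to second order. At such points we also have, on the slice,
\begin{equation}\label{eq:ddc}
dd^cv=-c\,\epsilon^{-3}(1-\chi)\,(L\ell)^*\omega_{WP}
\end{equation}
for a constant $c>0$.

\emph{Step 3: nondegeneracy.} We claim that each point of $\Xx$ has a neighborhood $U$ and a number $\epsilon_0>0$ with the following property. At all points of $\Delta|_U$ with $\epsilon<\epsilon_0$,
\begin{equation}\label{eq:tame}
\Omega_1(\zeta,I\zeta)>0\qquad\text{for }0\neq\zeta\in T_xZ,
\end{equation}
and $\Omega_1$ has $3g-3$ negative directions for the complex structure pulled back by $\psi$.

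Suppose first that $x\in O$. Then $(\Sigma,x)\in\Nn$, and the tangent space to the stratum of $\Nn$ consists of the vectors $(\Theta^{-1}\ell\zeta,\zeta)$. The map $dr$ is the projection onto this space along $T''$. Thus $d\psi$ is the identity on $T'$. It sends $\zeta\in T''$ to $(L\ell\zeta,\zeta_1)$, where $\zeta_1\in T''$ and $\ell\zeta_1=\Theta L\ell\zeta$. Hence
\[\psi^*\omega=\omega|_{T'}\oplus(\Theta L\ell)^*\kappa.\]
Since $\ell$ is conjugate linear, \eqref{eq:O} and \eqref{eq:ddc} give \eqref{eq:tame} for every $\epsilon$. For the pulled back complex structure, $T'$ is a positive complex subspace. Its $\Omega_1$-orthogonal $T''$ is mapped complex linearly onto $T_\Sigma\Tt$ by $L\ell$. There $\Omega_1$ becomes $\Theta^*\kappa$ minus a nonnegative multiple of $\omega_{WP}$, which is negative by \eqref{eq:O}.

Suppose next that $x\notin\operatorname{supp}\beta$. Then $\chi=0$ and $L=\epsilon\,\mathrm{Id}$. Differentials of smooth functions are locally bounded for the K\"ahler metrics of the strata, uniformly over all strata. This is because the $L^2$ norm of a harmonic $1$-form bounds its supremum, and hence the variation of the holonomy, locally uniformly in $(\Sigma,x)$. In coordinates on $\Qq$ we have $d\lambda=\sum d\Lambda_i\wedge dy_i$. On the vector $(\epsilon\ell\zeta,\zeta)$, the forms $d\Lambda_i$ are $O(|\zeta|)$ and the forms $dy_i$ are $O(|\ell\zeta|)$. Therefore
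\[\Omega_1(\zeta,I\zeta)\geq|\zeta|^2-C|\zeta|\,|\ell\zeta|+c\,\epsilon^{-1}|\ell\zeta|^2,\]
with $C$ locally bounded in $x$ and independent of $\epsilon$. This gives \eqref{eq:tame} when $\epsilon C^2<4c$. The map $d\psi$ identifies $\Omega_1$ with the form $\omega-c\,\epsilon^{-3}\pi^*\omega_{WP}$ at the point $r(\Sigma,x)\in\Nn$. This form is positive on $\ker d\pi$, and it has $3g-3$ negative directions as $\epsilon\to0$. It is nondegenerate for $\epsilon C^2<4c$, so its signature is the same throughout this range. This proves the claim.

\emph{Step 4: Moser's argument.} Choose a continuous invariant function $\epsilon:\Xx\to(0,1)$ small enough for Step 3. We require that $1/\epsilon$ is proper on $\Xx/\MCG$, and that $\epsilon$ is constant on each of the compact fibers of $p|_{\Xx_0}$. Put
\[s(x)=\big(p(x),\,q(p(x),x),\,\epsilon(x)\big).\]
This map is equivariant and proper. Apply Lemma \ref{lem:moser} to $\omega+d(t\theta)$. On slices this form is $(1-t)\omega+t\Omega_1$, which is nondegenerate along the graph of $s$ for $t\in[0,1]$, by \eqref{eq:tame}. There $\theta$ vanishes on the slices, so the flow fixes the graph. Its time one map $G$ is therefore defined near the graph, and $G^*\Omega_1=\omega+d\alpha$ with $\alpha$ horizontal. Thus $(\psi\circ G,\,v\circ G,\,\alpha)$ satisfies \eqref{eq:family}. Restrict it to a neighborhood of the graph whose fibers over $\Xx$ are connected. The signature is constant along these fibers, so we have an equivariant family.

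Near the graph of $s|_\Ff$ we have $\beta=\chi=1$. There $\psi=(p(x),x)$, $v=0$ and $\Lambda=0$. So $\theta=0$, $G$ is the identity, and the family is stationary and has the stated form.

\emph{Step 5: the set $\Xx_0$.} On $\Xx_0$ we have $q(p(x),x)=0$, so $s(\Xx_0)$ is a closed discrete subset of $B$. Around its points choose disjoint small balls, permuted by $\MCG$. Since $s$ is proper, each ball $B'$ can be taken so small that the family is defined on $B'\times s^{-1}(B')$ and stationary near $B'\times(s^{-1}(B')\cap\Ff)$. Pull the family back by an equivariant smooth map $B\to B$ which preserves each ball, is the identity outside the balls, and is constant near their centers. The new family is defined near the graph of $s$ and is unchanged near the graph of $s|_\Ff$. It is also stationary near the graph of $s|_{\Xx_0}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:etale}}

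\begin{proof}[Proof of Theorem \ref{thm:etale}]
Apply Theorem \ref{thm:h} to the family of Proposition \ref{prop:formal}. We get an equivariant solution $(\Phi,u)$ on $\Xx$, which is statement (1). Near $\Ff$ it satisfies $\Phi(x)=(p(x),x)$ and $u=0$, which is statement (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor}]
By Proposition \ref{prop:adm}, Theorem \ref{thm:etale} applies. Pull back the structure sheaf of $\Nn$ by $\Phi$. Since $\Nn$ is normal and $\Phi$ is equivariant, $\Xx$ becomes a normal complex space on which $\MCG$ acts holomorphically. Its strata are complex submanifolds, because those of $\Nn$ are. On each of them $\omega=\Phi^*\omega+dd^cu$ has type $(1,1)$, by Proposition \ref{prop:univ}(4). It is closed and nondegenerate, so it is a pseudo-K\"ahler form, and it has $3g-3$ negative directions.

The map $\pi\circ\Phi:\Xx\to\Tt$ is equivariant and holomorphic. It is a submersion on strata by Proposition \ref{prop:univ}(3), and it equals $p$ near $\Ff$. Finally, $\MCG$ acts properly discontinuously, so the statement about the quotient follows from Cartan's theorem on quotients of complex spaces.
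\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} D. Alessandrini and B. Collier, \emph{The geometry of maximal components of the $\mathsf{PSp}(4,\R)$ character variety}, Geom. Topol. 23 (2019), 1251--1337.

\bibitem{BGR} O. Biquard, O. Garc\'ia-Prada and R. Rubio, \emph{Higgs bundles, the Toledo invariant and the Cayley correspondence}, J. Topol. 10 (2017), 795--826.

\bibitem{BCGGO} S. Bradlow, B. Collier, O. Garc\'ia-Prada, P. Gothen and A. Oliveira, \emph{A general Cayley correspondence and higher Teichm\"uller spaces}, arXiv:2101.09377.

\bibitem{BILW} M. Burger, A. Iozzi, F. Labourie and A. Wienhard, \emph{Maximal representations of surface groups: symplectic Anosov structures}, Pure Appl. Math. Q. 1 (2005), 543--590.

\bibitem{BIW} M. Burger, A. Iozzi and A. Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010), 517--566.

\bibitem{Cao} S. Cao, \emph{An analytic construction of the universal moduli space of $\mathrm{SL}_r(\C)$-Higgs bundles}, arXiv:2609.25807.

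\bibitem{CTT} B. Collier, N. Tholozan and J. Toulisse, \emph{The geometry of maximal representations of surface groups into $\mathrm{SO}_0(2,n)$}, Duke Math. J. 168 (2019), 2873--2949.

\bibitem{CTW} B. Collier, J. Toulisse and R. Wentworth, \emph{Higgs bundles, isomonodromic leaves and minimal surfaces}, arXiv:2512.07152.

\bibitem{ES} C. El Emam and N. Sagman, \emph{Complex harmonic maps and rank 2 higher Teichm\"uller theory}, arXiv:2506.11746.

\bibitem{Fan} Y. Fan, \emph{Construction of the moduli space of Higgs bundles using analytic methods}, arXiv:2004.07182.

\bibitem{GGM} O. Garc\'ia-Prada, P. Gothen and I. Mundet i Riera, \emph{The Hitchin--Kobayashi correspondence, Higgs pairs and surface group representations}, arXiv:0909.4487.

\bibitem{Goldman} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984), 200--225.

\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

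\bibitem{GLA} \emph{The Gromov--Landweber--Adachi problem concerning complex structures on open manifolds}, preprint, arXiv:2612.37064.

\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

\bibitem{Hit87} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987), 59--126.

\bibitem{Hit92} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992), 449--473.

\bibitem{Hueb} J. Huebschmann, \emph{The singularities of Yang--Mills connections for bundles on a surface. I. The local model}, Math. Z. 220 (1995), 595--609.

\bibitem{KT} Y. Karshon and X. Tang, \emph{Symplectic excision}, arXiv:2101.03534.

\bibitem{Ker} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983), 235--265.

\bibitem{KW} I. Kim and X. Wan, \emph{K\"ahler metrics on the space of convex real projective structures compatible with the Goldman symplectic form}, arXiv:2612.04081.

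\bibitem{Lab06} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006), 51--114.

\bibitem{Lab08} F. Labourie, \emph{Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem{Lab17} F. Labourie, \emph{Cyclic surfaces and Hitchin components in rank 2}, Ann. of Math. 185 (2017), 1--58.

\bibitem{LM} F. Lalonde and D. McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. 141 (1995), 349--371.

\bibitem{Mar} V. Markovi\'c, \emph{Non-uniqueness of minimal surfaces in a product of closed Riemann surfaces}, Geom. Funct. Anal. 32 (2022), 31--52.

\bibitem{MSS} V. Markovi\'c, N. Sagman and P. Smillie, \emph{Unstable minimal surfaces in $\R^n$ and in products of hyperbolic surfaces}, arXiv:2206.02938.

\bibitem{RT} N. Rungi and A. Tamburelli, \emph{Pseudo-K\"ahler structure on the $\mathrm{SL}(3,\R)$-Hitchin component and Goldman symplectic form}, arXiv:2306.02699.

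\bibitem{SS} N. Sagman and P. Smillie, \emph{Unstable minimal surfaces in symmetric spaces of non-compact type}, arXiv:2208.04885.

\bibitem{Simpson} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79 (1994), 47--129, and 80 (1994), 5--79.

\bibitem{SL} R. Sjamaar and E. Lerman, \emph{Stratified symplectic spaces and reduction}, Ann. of Math. 134 (1991), 375--422.

\bibitem{Thurston} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\bibitem{Tromba} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\bibitem{Wolpert} S. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987), 275--296.

\end{thebibliography}

\end{document}
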